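\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{epigraph}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\Pic{\operatorname{Pic}}
\def\codim{\operatorname{codim}}
\def\Sym{\operatorname{Sym}}
\def\Ram{\operatorname{Ram}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Smooth Galois coverings of projective spaces]{Smooth Galois coverings of projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite group actions on smooth projective varieties with quotient $\PP^n$ are studied. It is shown that for $n\ge17$, with no restriction on the group or the variety, all of them come, up to unramified coverings, from two constructions: complex reflection groups, and families of divisors on orbifold curves. It is also shown that a smooth covering of $\PP^n$, $n\ge4$, of corank at most one is a divisor in a $\PP^1$-bundle or in the product of $\PP^n$ and a curve. Applications are given to Galois groups, ball quotients and pluricanonical generic coverings.
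\end{abstract}

\maketitle

\epigraph{\scriptsize Whenever you have to do with a structure-endowed entity $\Sigma$ try to determine its group of automorphisms\,\dots}{\small\it H.~Weyl, Symmetry, 1952.}

\section*{Introduction.}

\subsection{Terminology}
We work over $\mathbb C$, put $\PP=\PP^n$, and write $h$ for the hyperplane class and all its pull-backs. A {\it covering} is a finite surjective morphism $f:X\to\PP$ with $X$ normal and irreducible. It is {\it smooth} if $X$ is non-singular, and {\it Galois} if it is the quotient map of a faithful action of a finite group $G$. Its {\it weighted branch divisor} is the branch divisor together with the ramification orders.

By the Chevalley--Shephard--Todd theorem, a smooth Galois covering is locally the quotient map $V\to V/W$ of a complex reflection group. Such a germ is determined by its weighted branch divisor, by purity of the branch locus.

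For $p\mid m$, the reflection group $G(m,p,k)$ consists of the monomial $k\times k$ matrices whose non-zero entries are $m$-th roots of unity with product an $(m/p)$-th root of unity. Put $z_i=x_i^m$, $\beta=(x_1\cdots x_k)^{m/p}$, and
\begin{equation}\label{F}
F(z)=\prod_{i=1}^k(z-z_i)=z^k+a_1z^{k-1}+\dots+a_k,\qquad a_k=(-1)^k\beta^p .
\end{equation}
Then $a_1,\dots,a_{k-1},\beta$ are coordinates on the quotient. The symmetric group $S_k$ acts on the space $\sum x_i=0$. We include it in this notation by putting $m=p=1$ and $a_1=0$.

We now describe two kinds of global data. Each attaches to a point $b\in\PP$ some germs of maps $(\PP,b)\to(V/W,0)$. Germs with trivial group $W$ are discarded.

A {\it linear datum} consists of an irreducible reflection group $W\subset GL(V)$, with basic invariants $P_1,\dots,P_r$ of degrees $d_1,\dots,d_r$, and of forms $u_i$ on $\PP$ of degrees $\lambda d_i$, where $\lambda\in\mathbb Q_{>0}$. Near $b$ the dehomogenized forms define a map to $V/W$. Let $v\in V$ lie over the image of $b$, and let $W_v$ be its stabilizer. Locally $V/W$ is the product of $(V/V^{W_v})/W_v$ and $V^{W_v}$. The attached germ is the first component of the map.

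A {\it spectral datum} consists of
\begin{itemize}
\item a family of curves $Y\to\PP$, which is a product $\PP\times C$ with a smooth projective curve $C$, or a $\PP^1$-bundle;
\item an irreducible divisor $S\subset Y$, finite over $\PP$, whose degree $d$ is called the degree of the datum;
\item finitely many, possibly no, disjoint {\it marked sections} $q_j$ of $Y$, with integers $m_j\ge2$ and $p_j\mid m_j$ such that the divisor $q_j^*S$ is $p_j$ times a divisor.
\end{itemize}
It attaches a germ to each point $y\in S$ over $b$. Write $S$ near $y$ by a Weierstrass polynomial $z^k+a_1z^{k-1}+\dots+a_k$ in a fibre coordinate $z$. If $y$ is on no marked section, make $a_1=0$ and take the germ $(a_2,\dots,a_k)$, with group $S_k$. If $y\in q_j$, let $z$ vanish on $q_j$, write $a_k=(-1)^k\beta^{p_j}$, and take the germ $(a_1,\dots,a_{k-1},\beta)$, with group $G(m_j,p_j,k)$.

A finite collection of data is {\it transversal} if at every $b$ the product $\varphi_b:(\PP,b)\to V_b/W_b$ of all attached germs is a submersion. A Galois covering is {\it modelled} on the collection if its germs over every $b$ are pull-backs of $V_b\to V_b/W_b$ by $\varphi_b$. Two coverings modelled on the same transversal collection have a common finite unramified covering, namely a component of their normalized fibre product.

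For example, if $\lambda$ is an integer and the $u_i$ are general, the equations $P_i(v)=u_i$ define in $V\otimes\OO(\lambda)$ a smooth Galois covering modelled on a linear datum. If $\widetilde C\to\PP^1$ is a Galois covering with group $H$, then $\widetilde C^n\to\Sym^n\PP^1=\PP^n$ is Galois with group $H\wr S_n$. It is modelled on a spectral datum in which $S$ is the universal divisor and the branch points are marked. Further examples come from linear systems on curves of any genus, from pull-backs by general endomorphisms of $\PP^n$, and from fibre products.

\subsection{Principal results}
Which finite group actions on projective manifolds have quotient $\PP^n$? This question underlies the higher-dimensional Fenchel problem \cite{N} and the theory of Galois embeddings \cite{Y}. The answers known to us assume that $G$ or $X$ is of a special kind: $G$ abelian \cite{U2}, $X$ an abelian variety \cite{AL}, or $X=\PP^n$ \cite{LZ}. Examples from products of curves were studied by Uluda\u g \cite{U1}.

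In dimension two the supply of examples is enormous. It includes ball quotients \cite{DM,T} and the Galois closures of generic projections of all surfaces. Kharlamov and Kulikov \cite{KK} determined the automorphism groups of such closures for pluricanonical coverings of large degree in dimensions one and two. We show that in large dimension the situation is quite different, and the two constructions above account for everything.

\begin{thm}\label{main1}
Let $n\ge17$. A Galois covering of $\PP^n$ is smooth if and only if it is modelled on a transversal collection of linear and spectral data. One can take the linear data of rank at most $8$ and the spectral data of degree at least $9$.
\end{thm}

The bound does not depend on $G$ or $X$. It comes from the rank of $E_8$, and we do not claim that it is optimal. The theorem describes $X$ up to unramified coverings. It does not assert that every transversal collection is realized; a single hyperplane with a weight is not.

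The proof uses the next theorem, in which no group is given.

\begin{thm}\label{main2}
Let $n\ge4$ and let $\pi:S\to\PP^n$ be a smooth covering whose differential has corank at most one everywhere. Then $S$ embeds over $\PP^n$ as a divisor in a $\PP^1$-bundle if $b_1(S)=0$, and in $\PP^n\times C$, for a curve $C$ of genus $b_1(S)/2$, if $b_1(S)>0$.
\end{thm}

The generic coverings of \cite{KK} are locally of the form \eqref{F} with $m=1$, so Theorem \ref{main2} describes all of them in dimension $n\ge4$. It fails for $n=2,3$. It implies that for $n\ge4$ there are no $m$-canonical generic coverings with $m\ge2$.

Theorem \ref{main1} implies that for $n\ge17$ the group $G$ is a central product of complex reflection groups and of groups mapping onto large symmetric groups. In particular, it is never non-abelian simple. It also implies that $\PP^n$ is then not a quotient of a manifold with ample cotangent bundle, nor of the complex ball by a cocompact lattice.

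Several tools are borrowed. Our use of the connectedness theorem follows \cite{FH,GL}, and the passage to the join in Lemma \ref{pic} is Deligne's, see \cite{FL}. Fibre products of generic coverings and the Hodge index theorem were used by Kulikov \cite{Ku}. The correspondence between spectral and Galois coverings is that of \cite{DG}. Extending objects through formal neighbourhoods is Grothendieck's method, see \cite{H}.

\subsection{Contents of the paper}
Section 1 studies the stabilizers. It produces the linear data and puts the remaining stabilizers in a compatible monomial form. Section 2 proves Theorem \ref{main2} and is independent of Section 1. Section 3 constructs the spectral data and proves Theorem \ref{main1}. The applications are in Section 4.

\section{Mirrors and flats.}

\subsection{Preliminary definitions}
We use the following facts repeatedly.

(A) \cite{LT} The pointwise stabilizer of a subspace in a reflection group is a reflection group, called parabolic. An irreducible reflection group of rank at least $9$ is $S_l$ or $G(m,p,l)$ with $m\ge2$. Up to multiplying coordinates by roots of unity, a parabolic subgroup of $G(m,p,l)$ is a product of some $G(m,p,k)$ and of symmetric groups, acting on disjoint sets of coordinates. For $m\ge2$ the only reducible group $G(m,p,k)$ is $G(2,2,2)$. For $m\ge2$ and $l\ge5$ the reflection group $G(m,p,l)$ is not a symmetric group, and it determines $m$, $p$ and the set of coordinate axes.

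(B) \cite{FH} If $A,A'$ are irreducible varieties, finite over $\PP$, and $\dim A+\dim A'>n$, then $A\times_{\PP}A'$ is connected. If $A\to\PP$ is unramified and $\dim A>n/2$, it is a closed embedding.

In Sections 1 and 3, $f:X\to\PP$ is a smooth Galois covering with group $G$, and $n\ge17$. The stabilizer $G_x$ of a point acts as a reflection group in suitable local coordinates, which we call {\it linear}. A {\it factor} of $G_x$ is a product of some of its irreducible components. These components correspond to the connected components of the graph joining the reflecting hyperplanes whose reflections do not commute. Since $\PP$ is simply connected, $G$ is generated by reflections.

A {\it flat} is a connected component $Z$ of the fixed set of a subgroup of $G$. It is smooth. Let $W_Z$ and $N_Z$ be its pointwise and setwise stabilizers, and let $\nu_Z:Z/N_Z\to\PP$ be the induced map. The flats through $x$ correspond to the parabolic subgroups of $G_x$. A {\it mirror} is a flat of codimension one. A flat $Z\ne X$ is {\it indecomposable} if $W_Z$ acts irreducibly on its normal spaces.

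Let $W'\subset GL(V')$ be a factor of $G_x$. A germ $(\PP,f(x))\to V'/W'$ {\it represents} $W'$ if two conditions hold. Its components generate the ideal of the image of the fixed germ of $W'$. And it pulls the weighted branch divisor of $V'\to V'/W'$ back to the image of the mirrors of $W'$, with their weights. If $G_x$ is a product of represented factors, the product of the representing germs is a submersion, and it induces the germ of $f$. So our task is to find data which represent all the factors.

\begin{lem}\label{conn}
Let $A$ be an irreducible subvariety of a flat $Z$ with $\dim A>\codim Z$. Suppose that $\nu_Z$ is unramified along the image $A'$ of $A$. Then $Z\cap f^{-1}f(A)=N_Z\cdot A$, and this set is connected.
\end{lem}

\begin{proof}
The graph of $A'$ is open and closed in $A'\times_{\PP}(Z/N_Z)$, so by (B) it is the whole of it. The set in question is $Z\times_{\PP}f(A)$, which is connected by (B).
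\end{proof}

\subsection{Linear data}

\begin{prop}\label{linear}
Let $Z$ be minimal among the indecomposable flats, and let $r=\codim Z\le8$. Put $W=W_Z$ and let $\mathcal F$ be the set of mirrors containing $Z$. Then:
\begin{itemize}
\item[(i)] $Z$ is $G$-invariant, and the reflections in mirrors outside $\mathcal F$ commute with $W$;
\item[(ii)] the mirrors of $\mathcal F$ are ample;
\item[(iii)] there is a linear datum with group $W$ which represents, at every $x\in X$, the factor of $G_x$ generated by the reflections in the mirrors of $\mathcal F$ through $x$.
\end{itemize}
\end{prop}

\begin{proof}
By minimality $W$ is a factor of $G_x$ for each $x\in Z$. Hence $\nu_Z$ is unramified, and it is an embedding since $n-r>n/2$. If $x\in Z\cap gZ$, then $g^{-1}x=ax$ with $a\in N_Z$, and $ga\in G_x\subset N_Z$. So distinct translates of $Z$ are disjoint. Their union $X\times_{\PP}f(Z)$ is connected, whence $Z=f^{-1}f(Z)$. Thus every mirror meets $Z$, which gives (i). Also, the class of $Z$ is a positive multiple of $h^r$.

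The normal bundle of $Z$ is $V\otimes L_Z$, where $V$ is the reflection representation and $L_Z$ is a line bundle. Each mirror of $\mathcal F$ restricts to $L_Z$. The difference $\delta$ of two of them therefore has $\delta h^{n-1}=\delta^2h^{n-2}=0$, and it is numerically trivial by the Hodge index theorem. The sum of the mirrors of $\mathcal F$ is $G$-invariant, hence proportional to $h$. This proves (ii).

It follows that $Z$ is the transversal intersection of $r$ of these mirrors. By the Lefschetz theorem $\Pic X\to\Pic Z$ is injective, so they all lie in one linear system $|L|$. By the Koszul complex and Kodaira vanishing, differentiation along $Z$ identifies $H^0(I_Z\otimes L)$ with $V^*$. We obtain $\xi\in V\otimes H^0(L)$ such that, for each reflecting hyperplane $\alpha=0$, the section $\alpha(\xi)$ is an equation of the corresponding mirror.

Lift each reflection of $G$ to $L$ so that it acts trivially over its mirror. Look at a point where the mirror meets $Z$. One sees that the lift acts on $V^*$ as the reflection itself if the mirror is in $\mathcal F$, and trivially otherwise. Hence the scalars in the group generated by the lifts belong to $W$, and their orders divide $e=\gcd(d_i)$. So $G$ acts on $L^e$, with all stabilizers acting trivially on the fibres. Therefore $L^e$ descends to $\PP$, and $P_i(\xi)=f^*u_i$ for forms $u_i$ of degrees proportional to $d_i$.

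Near $x$, trivialize $L$ by a root of a frame pulled back from $\PP$, and put $v=\xi(x)$. The mirrors of $\mathcal F$ through $x$ are those with $\alpha(v)=0$. Their reflections generate $W_v$, which is a factor of $G_x$ by (i). The component of $\xi$ in $V/V^{W_v}$ is equivariant. Its derivative is non-zero on each irreducible summand, because the $\alpha(\xi)$ are reduced equations. So it is part of a system of linear coordinates, which proves (iii).
\end{proof}

By (i), the sets $\mathcal F$ of different $Z$ are disjoint. For an indecomposable flat there are two possibilities. Either all mirrors containing it belong to one $\mathcal F$, or none of them belongs to any. In the second case we call the flat {\it classical}. A minimal indecomposable flat inside a classical one is classical and has codimension at least $9$. So the group of a classical flat is a parabolic subgroup of some $S_l$ or $G(m,p,l)$ with $l\ge9$.

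\subsection{Special flats}
Small parabolic subgroups can be written in monomial form in several ways, for example $S_3=G(3,3,2)$ and $S_4=G(2,2,3)$. We show that the global geometry selects one of them.

The {\it coordinate flats} of $G(m,p,l)$, $m\ge2$, are the subspaces $\{x_i=0,\ i\in J\}$, where $|J|\ge2$, or $|J|=1$ and $p<m$. An irreducible factor of $G_y$ is {\it large} if its flat is classical and it is $G(m,p,l)$ with $m\ge2$, $l\ge5$. A flat $Z$ is {\it special} if at some point it is a coordinate flat of a large factor. Let $Z^\circ$ be the set of all such points. Each of them identifies $W_Z$ with $G(m,p,k)$, where $k=\codim Z$.

\begin{lem}\label{circ}
The set $Z^\circ$ is connected. It meets every flat which lies in $Z$ and has codimension at most $5$ in $X$.
\end{lem}

\begin{proof}
If $k\ge5$, then $Z^\circ=Z$ by (A). Otherwise, again by (A), $Z^\circ$ is a union of special flats of codimension $5$. Let $A$ be one of them. The stabilizer of a coordinate flat of codimension $k$ in $G(m,p,l)$ acts on that flat as $G(m,1,l-k)$, whose basic invariants are restrictions of the $a_i$. So $\nu_Z$ is unramified along $A$. By Lemma \ref{conn}, $Z\cap f^{-1}f(A)$ is a connected subset of $Z^\circ$. It meets each flat $A'\subset Z$ of codimension at most $5$, because $f(A')$ meets $f(A)$. Both assertions follow.
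\end{proof}

The numbers $m,p$, the subgroup of diagonal matrices in $W_Z$, and the set of coordinate flats of $W_Z$ are locally constant on $Z^\circ$. By the lemma they depend only on $Z$. The coordinate flats of $W_Z$ are again special, with the induced structure.

\begin{prop}\label{clusters}
At each $x\in X$ there are linear coordinates in which $G_x$ is the product of the factors from Proposition {\rm\ref{linear}}, of groups $S_k$, and of groups $G(m,p,k)$ with $m\ge2$. They can be chosen so that the special flats through $x$ are exactly the coordinate flats of the groups of the last kind, with the same $m$, $p$ and diagonal subgroups.
\end{prop}

\begin{proof}
We claim that each special flat $Z\ni x$ is a coordinate flat of $W_{Z'}$ for some special $Z'\ni x$ whose group is a factor of $G_x$. If $\codim Z\ge5$, this holds because $x\in Z^\circ$. Let $\codim Z\le4$, and suppose that $W_Z$ is not a factor. Choose a mirror through $x$ which does not contain $Z$ and whose reflections do not commute with $W_Z$. It cuts on $Z$ a flat $Z_1\ni x$, and $Z_1$ contains a point of $Z^\circ$. At that point the mirror must be $x_i=\zeta x_j$ with $i\in J$, $j\notin J$. So $Z_1$ is special and $Z$ is a coordinate flat of $W_{Z_1}$. The claim follows by descending induction on the codimension.

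Suppose that two different factors $W_{Z'}$, $W_{Z''}$ of this kind share an irreducible component. By (A) we may assume that $W_{Z'}=G(2,2,2)$, that $\codim Z''\le2$, and that both flats lie in a mirror $R$. The component of $Z'\cap Z''$ through $x$ has codimension at most $3$, so it contains a point $y\in (Z')^\circ$. By the claim at $y$, both $Z'$ and $Z''$ are coordinate flats of one large factor. But $Z'$ is its only coordinate flat of codimension at most $2$ inside $R$, a contradiction.

Each remaining irreducible factor either belongs to a linear datum, or has a classical flat which is not special. In the latter case it is a symmetric group, by (A).
\end{proof}

We call the factors $S_k$ and $G(m,p,k)$ of Proposition \ref{clusters} the {\it ordinary} and the {\it special clusters} at $x$, and $k$ their {\it size}. A classical mirror which is not special is called {\it ordinary}. At each of its points it has the form $x_i=\zeta x_j$ in some cluster.

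\section{Proof of Theorem \ref{main2}.}

The ramification divisor of a smooth covering of degree at least $2$ is ample \cite{E}. So Theorem \ref{main2} follows from the next statement, whose greater generality is needed in Section 3.

\begin{prop}\label{embed}
Let $n\ge4$ and let $\pi:S\to\PP$ be a covering of degree $d\ge2$. Suppose that $S$ has quotient singularities and is locally a hypersurface $F(z)=0$ in $\PP\times\mathbb C$, with $F$ monic in $z$. Suppose that the ramification divisor $D=\{F'(z)=0\}$ is ample. Then the conclusion of Theorem {\rm\ref{main2}} holds.
\end{prop}

Kodaira vanishing, the Hodge decomposition and the hard Lefschetz theorem hold on $S$.

\subsection{The fibre square}
Let $\Gamma=S\times_{\PP}S$, and let $\Delta$ be its diagonal. Let $S'$ be the residual scheme, given near $\Delta$ by $(F(z_1)-F(z_2))/(z_1-z_2)=0$. Then $\Delta\cap S'=D$. This is a Cartier divisor on $S'$ with equation $z_1-z_2$. The ideals of $\Delta$ and $S'$ in $\OO_\Gamma$ are $\OO_{S'}(-D)$ and $\OO_\Delta(-D)$ respectively. Subscripts $1,2$ on cohomology classes denote pull-backs from the factors of $S\times S$.

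\begin{lem}\label{pic}
The map $H^2(S\times S,\mathbb Z)\to H^2(S',\mathbb Z)$ is onto, with kernel $\mathbb Z(h_1-h_2)$. The kernel of the restriction on $H^3$ is $(h_1-h_2)H^1(S\times S)$. Moreover, $H^0(\OO_{S'})=\mathbb C$, and $\Pic(S\times S)\to\Pic S'$ is onto.
\end{lem}

\begin{proof}
Let $\mathcal J\to S\times S$ be the $\mathbb C^*$-bundle with Euler class $h_1-h_2$. It is a local complete intersection of dimension $2n+1$, finite over the complement of two disjoint $n$-planes in $\PP^{2n+1}$. The preimage of a third $n$-plane, lying in this complement, is $\Gamma$. The Lefschetz theorem for local complete intersections (\cite[II.1.2]{GM}, \cite[\S9]{FL}) says that the pair $(\mathcal J,\Gamma)$ is $n$-connected.

Since $S\setminus D$ is smooth and affine, $H^i(\Gamma,S')=H^i(S,D)=0$ for $i<n$. So $H^i(\mathcal J)\to H^i(S')$ is bijective for $i\le2$ and injective for $i=3$. The Gysin sequence gives the first two assertions, as multiplication by $h_1-h_2$ is injective on $H^1(S\times S)$.

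The ideal of $\Gamma$ in $S\times S$ has a Koszul resolution with terms
$$\mathcal K_k=\pi^*\OO(-k)\boxtimes\pi^*\Omega^k_{\PP}(k),\qquad 1\le k\le n.$$
By Kodaira vanishing, $H^j(\mathcal K_k)=0$ for $j<n$, and $H^n(\mathcal K_n)=H^{n+1}(\mathcal K_n)=0$. Also $H^n(\mathcal K_{n-1})=0$, since the Euler sequence shows that $\pi^*T_{\PP}(-2)$ has no sections. So the ideal has no $H^1$ and no $H^2$. Further, $H^i(\OO_\Delta(-D))=0$ for $i\le3$. Thus $H^i(\OO_{S\times S})\to H^i(\OO_{S'})$ is bijective for $i\le1$ and injective for $i=2$. The exponential sequence gives the last assertion.
\end{proof}

Choose $\mathcal M\in\Pic(S\times S)$ restricting to $\OO_{S'}(D)$. Then $I_\Delta\otimes\mathcal M\simeq\OO_{S'}$. So $\mathcal M|_\Gamma$ has a section $s$, unique up to a scalar, whose zero scheme is exactly $\Delta$.

\subsection{The case $b_1(S)=0$}
Here $\mathcal M=A'\boxtimes A$, and $A\boxtimes A'$ also restricts to $\OO_{S'}(D)$. By Lemma \ref{pic}, $A'=A(k)$ for an integer $k$. Thus $s$ is a section of $(\pi_*A)^{\otimes2}(k)$. The exchange of factors multiplies $s$ by $\pm1$. The sign is minus, since near $D$ the section is a unit times $z_1-z_2$.

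We show that this skew form has rank at most two. This is clear for $d\le3$. Otherwise let $y_1,\dots,y_d$ be the maps to $S$ from the Galois closure of $\pi$. Put $s_{ij}=s(y_i,y_j)$, and let $D_{ij}$ be its zero divisor. All $D_{ij}$ have the same degree with respect to $h$, because all $y_i^*A$ do. This degree is positive, since $D\ne0$. Consider
$$\Phi=s_{12}s_{34}-s_{13}s_{24}+s_{14}s_{23}\in H^0(\OO(D_{12}+D_{34})).$$
Over a small ball in $\PP$, embed $S$ in the product of the ball and a disjoint union of discs, and extend $s$ to a skew function of two fibre variables. Then $\Phi$ becomes an alternating function of four fibre variables. It is divisible by the product of the differences of those variables which lie in a common disc. So $\Phi$ vanishes on the sum of all six divisors $D_{ij}$, $1\le i<j\le4$. Comparing degrees gives $\Phi=0$. The same holds for any four indices, and these are the Pl\"ucker relations.

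The section $s$ vanishes identically on no fibre of $\Gamma\to\PP$. It therefore defines a subbundle $E\subset\pi_*A$ of rank two, and locally
$$s=u(y)v(y')-v(y)u(y')$$
for a basis $u,v$ of $E$. If $u$ and $v$ had a common zero $y$, then $s$ would vanish on $\{y\}\times_{\PP}S$. This scheme has length $d$, so it is not contained in $\Delta$. Hence $u,v$ define a morphism $S\to\PP(E)$. The fibre square of this morphism is the zero scheme of $s$, that is $\Delta$. It is thus a finite monomorphism, hence a closed embedding.

\subsection{The case $b_1(S)>0$}
For $\omega\in H^1(S)$ the class $\omega_1-\omega_2$ vanishes on a neighbourhood of $D$ in $S'$. By Lemma \ref{pic}, the class $c=c_1(\mathcal M)$ satisfies
\begin{equation}\label{rel}
c\,(\omega_1-\omega_2)=(h_1-h_2)(\theta_1+\theta'_2)
\end{equation}
for some $\theta,\theta'\in H^1(S)$ depending on $\omega$. Write $c=\alpha_1+\alpha'_2+\delta$ with $\delta\in H^1\otimes H^1$. The component of \eqref{rel} in $H^2\otimes H^1$ is
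\begin{equation}\label{rel2}
\delta\,\omega_1=\alpha\otimes\omega+h\otimes\theta'.
\end{equation}

First observe that any class which satisfies \eqref{rel} and has $\delta=0$ is a multiple of $h_1-h_2$. Indeed, \eqref{rel2} gives $\alpha=\lambda h$. The component in $H^1\otimes H^2$ gives $\alpha'=\lambda'h$ and $\theta=-\lambda'\omega$. The component in $H^3\otimes H^0$ gives $(\lambda+\lambda')h\omega=0$, so $\lambda+\lambda'=0$. Our class $c$ is non-zero on $S'$, so it has $\delta\ne0$.

Regard $\delta$ as a map $H^1(S)^*\to H^1(S)$. Its image is a non-zero Hodge substructure, so it contains a holomorphic form $\eta\ne0$. By \eqref{rel2}, $\eta\wedge\omega$ lies in the span of $\alpha$ and $h$, which is of type $(1,1)$. So $\eta\wedge\omega=0$ for every holomorphic $\omega$. Hence the Albanese map is a fibration $\phi:S\to C$ over a smooth curve, and $H^1(S,\mathbb Z)=H^1(C,\mathbb Z)$.

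The class of a fibre of $\phi$ is not proportional to $h$. So \eqref{rel2}, read modulo $h$, shows that $\delta$ is proportional to the middle K\"unneth component of the diagonal $\Delta_C\subset C\times C$. That component is unimodular, so the ratio is a non-zero integer $e$. Put $B=(\phi\times\phi)^*\OO(\Delta_C)$. The observation above applies to $c-e\,c_1(B)$, and gives $D\equiv eB$ on $S'$.

On $\Gamma$ the equation of $\Delta_C$ vanishes on $\Delta$. It therefore equals $ws$ for some $w\in H^0(S',B(-D))$. On an irreducible component of $S'$ where $w$ is not identically zero we have
$$\deg B=\deg D+\deg\operatorname{div}w,\qquad \deg D=e\deg B .$$
All three degrees are non-negative and $e$ is a non-zero integer, so $w$ has no zeros on that component. As $S'$ is connected, $w$ vanishes either everywhere or nowhere. In the first case $\phi$ would factor through $\PP$, which is impossible. So the fibre square of $(\pi,\phi):S\to\PP\times C$ is $\Delta$, and this map is a closed embedding. \qed

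\section{Proof of Theorem \ref{main1}.}

A covering modelled on a transversal collection is clearly smooth. For the converse, it remains to represent the clusters of Proposition \ref{clusters}.

\subsection{Local behaviour along an ordinary mirror}
Fix an ordinary mirror $R$, with normal bundle $L$. We write line bundles additively. At a point of $R$ we use the notation \eqref{F} for its cluster, of size $l$, arranged so that $R=\{x_1=x_2\}$.

An indecomposable flat $Z\subset R$ which is not special can be written locally as $x_1=\dots=x_k$. We call $k$ its size. Let $\Theta_Z$ be the sum of the flats of size $k+1$ in $Z$. Its local equation on $Z$ is $\prod_{j>k}(z_1-z_j)$. The divisor $\Theta=\Theta_R$ is the locus where the cluster of $R$ has size at least $3$. It is non-empty because $R$ is classical.

Let $Q$ run through the special flats of codimension two which lie in $R$. They are disjoint divisors on $R$, with local equation $x_1=0$, and each has its own pair $(m,p)$. Put
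$$\kappa=L+\sum(m-1)Q,\qquad \gamma=\Theta+2\kappa,\qquad M=\gamma-\sum_{p>1}mQ .$$

\begin{lem}\label{classes}
For a flat $Z$ of size $k$ one has $\Theta_Z=(\gamma-k\kappa)|_Z$. The bundle $M$ is a quotient of $f^*T_{\PP}|_R$, and hence is ample.
\end{lem}

\begin{proof}
Let $Z'\subset Z$ have size $k+1$. The mirrors containing $Z'$ are conjugate under $W_{Z'}$, so the normal bundle of $Z'$ in $Z$ is $L$. Divide the equation of $\Theta_Z$ by $x_1-x_{k+1}$ and restrict to $Z'$. This gives $\Theta_Z|_{Z'}=\kappa+\Theta_{Z'}$, and the first assertion follows by induction.

Consider the local section $\eta=\sum z_1^{l-i}da_i$ of $f^*\Omega_{\PP}|_R$. Differentiating $F(z_1)=0$ shows that it annihilates the image of $T_R$. Put $\eta_0=\eta$ if $p=1$ and $\eta_0=\eta/z_1$ if $p>1$. In the second case $z_1$ divides $\beta^{p-1}$ on $R$. So $\eta_0$ is regular, and it is nowhere zero because the coefficient of $da_l$, respectively of $da_{l-1}$, is $1$. Thus the annihilator of the image of $T_R$ is a line subbundle. Let $M_0$ be its dual.

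Apply $\eta_0$ to the second derivative of $f$ in the direction normal to $R$. This defines a map $L^{\otimes2}\to M_0$. To compute it, put $x_1=u+\varepsilon$ and $x_2=u-\varepsilon$. Then
$$F(u^m)=-m^2u^{2m-2}\varepsilon^2\prod_{j>2}(u^m-z_j)+O(\varepsilon^3).$$
So the map vanishes on $\Theta+\sum(2m-2)Q-\sum_{p>1}mQ$, and $M_0=M$.
\end{proof}

\begin{lem}\label{Q}
The variety $\bar Q=f(Q)$ is smooth, and $\Pic\bar Q=\mathbb Zh$. The points where the cluster of $Q$ has size at least $3$ form a smooth ample divisor $T\subset\bar Q$, whose pull-back is $\Theta|_Q$. If $p>1$, the normal bundle $\mathcal N$ of $\bar Q$ fits on $Q$ in an exact sequence
$$0\to M'\to f^*\mathcal N\to M\to0,$$
where $M\equiv\mu h$, $M'\equiv\gamma/p\equiv\mu'h$, and $\mu>\mu'>0$.
\end{lem}

\begin{proof}
By Proposition \ref{clusters}, $\nu_Q$ is unramified, with local image $a_{l-1}=\beta=0$. By (B) it is an embedding. A smooth subvariety of codimension two in $\PP^n$, $n\ge6$, has Picard group $\mathbb Zh$ \cite{La}. The divisor $T$ is given by $a_{l-2}=0$, and $a_{l-2}=\pm\prod_{j>2}z_j$ on $Q$.

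All mirrors containing $Q$ restrict on $Q$ to classes numerically equivalent to $L$. This is clear if $W_Q$ is irreducible. If $W_Q=G(2,2,2)$, the two classes agree on each component of the ample divisor $\Theta|_Q$, and the Hodge index theorem applies. Thus $2L|_Q$ is the class of the equivariant bundle $\det N_{Q/X}$, and so is proportional to $h$. For $p>1$ we have on $Q$
$$\gamma\equiv2mL+\Theta,\qquad M\equiv mL+\Theta=\tfrac12(\gamma+\Theta).$$

The map $f^*T_{\PP}\to M$ factors on $Q$ through $f^*\mathcal N$. Let $M'$ be the kernel. By adjunction,
$$f^*\det\mathcal N=\det N_{Q/X}+\Ram(X/\PP)|_Q-\Ram(Q/\bar Q).$$
The first term and the mirrors containing $Q$ contribute $(m+2m/p)L$. For $j>2$ the divisor $x_j=0$ of $Q$ has multiplicity $2m+m/p-1$ in the rest of the second term, $m-1$ in the third term, and $m$ in $\Theta$. All other contributions cancel. So $f^*\det\mathcal N\equiv(m+2m/p)L+(1+1/p)\Theta$, and $M'\equiv\gamma/p$.

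We know that $\mu>0$. The self-intersection formula gives $\mu\mu'=\deg\bar Q$, so $\mu'>0$. Finally, $M\equiv\frac12(pM'+\Theta)$ gives $\mu>\mu'$.
\end{proof}

\subsection{Positivity}
The mirror $R$ need not be ample, and it may have negative self-intersection. The following lemma replaces ampleness.

\begin{lem}\label{pos}
The classes $\gamma$ and $\kappa+\Theta$ are ample on $R$. The divisor $\Theta$ is connected, and $\pi_1(\Theta)\to\pi_1(R)$ is an isomorphism.
\end{lem}

\begin{proof}
The class $\gamma$ is the sum of the ample class $M$ and an effective divisor, on whose support $\gamma$ is ample by Lemma \ref{Q}. So $\gamma$ is ample.

Let $Z$ have size $k$, and let $Z'$ be a component of $\Theta_Z$. By Lemma \ref{classes},
$$(k+1)\,\Theta_Z|_{Z'}=\gamma+k\,\Theta_{Z'} .$$
By descending induction on $k$, each $\Theta_Z$ is ample on its own support, and therefore nef. In particular $\kappa+\Theta=\frac12(\gamma+\Theta)$ is ample.

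Suppose that an irreducible subvariety $A\subset R$ of dimension at least $2$ misses $\Theta$. Then it misses every $Q$, since $\Theta|_Q$ is ample. So the cluster of $R$ is an ordinary $S_2$ along $A$, and $\nu_R$ is unramified there. Since $f(A)$ meets $f(\Theta)$, Lemma \ref{conn} shows that $\Theta$ meets $N_R\cdot A$. This is a contradiction, because $\Theta$ is $N_R$-invariant.

A multiple of an effective divisor with ample normal bundle is base point free \cite[III.4.2]{H}. The morphism defined by such a multiple of $\Theta$ has its exceptional locus disjoint from $\Theta$, so it contracts at most finitely many curves. For a morphism of this kind from a projective manifold of dimension at least $3$, the preimage of a hyperplane is connected and has the same fundamental group as the manifold \cite[II.1.1]{GM}.
\end{proof}

\subsection{Construction of the spectral coverings}

\begin{prop}\label{spectral}
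There are finitely many coverings $S\to\PP$, each satisfying the hypotheses of Proposition {\rm\ref{embed}}, with the following property. For each $x\in X$, their ramification points over $f(x)$ correspond bijectively to the clusters of size at least $2$ at $x$. At such a point $S$ is the hypersurface $F(z)=0$ of the cluster.
\end{prop}

\begin{proof}
{\it Step $1$: indices.} A cluster of size $k\ge3$ at $x$ has a canonical set of $k$ indices. Indeed, its quotient by the diagonal subgroup is $S_k$, with prescribed transpositions, and an index is determined by its stabilizer. An ordinary mirror $x_i=\zeta x_j$ has two {\it ends}, $i$ and $j$. For $k=2$ an index is not determined by its stabilizer, and we must define the indices globally.

The ends of $R$ form an unramified double covering of $\Theta$. By Lemma \ref{pos} it extends uniquely to an unramified double covering $\widetilde R\to R$. By uniqueness, $G$ acts on the disjoint union of all $\widetilde R$. For the $m$ ordinary mirrors containing a given $Q$, these coverings are identified over the ample divisor $\Theta|_Q$. The identifications extend uniquely, and hence compatibly, to $Q$. We define the indices of a cluster of size $2$ to be the points of the fibre of $\widetilde R$, for any ordinary mirror $R$ of the cluster.

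The group $G_x$ acts on this two-element set in the expected way. For elements of the cluster, move $x$ along the flat of the cluster to a point of $\Theta$. For a reflection in a mirror $R'$ of another factor, move $x$ along the flat $R\cap R'$ to a point of $\Theta$. This is possible by the proof of Lemma \ref{pos}. The reflections in $R$ and $R'$ commute and this flat is not special, so there the reflection in $R'$ fixes both ends of $R$.

\smallskip
{\it Step $2$: a neighbourhood of the ramification divisor.} Let $\Sigma$ be the set of pairs $(x,i)$, where $i$ is an index of a cluster of size at least $2$ at $x$. It is a compact space, obtained by gluing the $\widetilde R$. Near $(x,i)$ it maps homeomorphically onto the union of the mirrors with end $i$.

Take balls of a fixed small radius, for an invariant metric, around the images of the points of $\Sigma$. Glue the balls belonging to nearby points of $\Sigma$. This gives a complex manifold $\widetilde U\supset\Sigma$ with an action of $G$ and an equivariant local isomorphism to $X$.

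Let $D$ be a connected component of $\Sigma/G$, and let $U$ be a small neighbourhood of it in $\widetilde U/G$. At the image of $(x,1)$, the space $U$ is the quotient of $(X,x)$ by the stabilizer of the index $1$. The function $z=z_1$ maps it birationally onto the hypersurface $F(z)=0$. This hypersurface is normal, being smooth outside $z=a_{l-1}=\beta=0$, so the map is an isomorphism.

Moreover, $D$ is the ramification divisor $F'(z)=0$. Since $F'(z_1)=\prod_{j>1}(z_1-z_j)$, the bundle $\OO(D)$ pulls back on $\widetilde R$ to $\kappa+\Theta$. So $\OO(D)|_D$ is ample.

\smallskip
{\it Step $3$: filling.} Choose a metric on $\OO(D)$ with positive curvature near $D$. Minus the logarithm of the norm of the equation of $D$ is strictly plurisubharmonic on the manifold $U\setminus D$, and tends to $+\infty$ at $D$. By the theorem of Rossi and Andreotti--Siu \cite{R,AS}, a strongly pseudoconcave end of dimension at least $3$ can be filled in by a normal Stein space. So a smaller $U$ is an open subset of a compact connected normal space.

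By the Hartogs--Levi theorem, $U\to\PP$ extends meromorphically to this space. Normalize the graph and take the Stein factorization. We get a covering $\pi:S\to\PP$ which contains a neighbourhood of $D$ in $U$.

We check that $\pi$ has no other ramification. Let $A$ be the minimal resolution of the preimage of a general plane. By the cone theorem $K_A+3h$ is nef: an extremal rational curve negative for it would be a $(-1)$-curve with $h=0$. This class is that of the ramification divisor of $A$ over the plane. That divisor is the disjoint union of a part lying over $D$ and a remainder. The remainder is nef and orthogonal to the pull-back of $D$, whose square is positive. So the remainder is zero. By purity, $\pi$ is unramified outside $D$.

Finally, $D$ meets every irreducible curve $A_1\subset S$. Otherwise the graph of $A_1$ would be open and closed in the connected set $A_1\times_{\PP}S$, and $\pi$ would have degree one. By the Nakai--Moishezon criterion, $D$ is ample.
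\end{proof}

By Proposition \ref{embed}, each $S$ is a divisor in a product or in a $\PP^1$-bundle $Y$. Its degree is at least $9$, since every ordinary mirror lies somewhere in a cluster of size at least $9$. At a ramification point, $z$ extends to a fibre coordinate on $Y$, and $F$ is the Weierstrass polynomial of $S$.

\subsection{Marked sections}
Fix $\bar Q$ and $T$ as in Lemma \ref{Q}. The clusters of $Q$ give a lift of $\bar Q$ to one of the coverings $S\subset Y$.

\begin{prop}\label{marked}
There are a section $q$ of $Y$ and a hypersurface $H\subset\PP$ such that $q^*S=pH$ and $q\cap D$ is the lift of $\bar Q$. At each point of $\bar Q$, the germ attached to $(q,m,p)$ represents the cluster. If $p<m$, then $H$ is the image of the special mirrors containing $Q$.
\end{prop}

\begin{proof}
{\it Step $1$: the hypersurface.} We find a hypersurface $H$ which is smooth along $\bar Q$ and which, at each point of $T$, is $\beta=0$ in suitable linear coordinates. If $p<m$, take the image of a special mirror containing $Q$. It is smooth by Proposition \ref{clusters} and (B).

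Let $p=m$. Now $\beta=0$ is not part of the branch divisor, and it depends on the coordinates. By Kodaira vanishing the sequence of Lemma \ref{Q} splits. The resulting subbundle $M\subset f^*\mathcal N$ is the maximal destabilizing one. So it is $N_Q$-invariant and descends, giving an exact sequence
$$0\to\OO(\mu)\to\mathcal N\to\OO(\mu')\to0$$
on $\bar Q$. For $j\ge2$ the bundle $\Sym^j\mathcal N^*\otimes\OO(\mu')$ is filtered by negative line bundles, so it has no $H^1$. Hence the nowhere vanishing section of $\mathcal N^*(\mu')$ lifts to a section of $\OO(\mu')$ on the formal completion of $\PP$ along $\bar Q$.

By \cite{HM}, formal rational functions along a connected positive-dimensional subvariety of $\PP$ are rational. So this section is rational. It has no poles, since they would meet $\bar Q$. Let $H$ be its zero divisor.

At a point of $T$ we have $l\ge3$, and $\eta_0=da_{l-1}$ at that point. This covector is non-zero on $\OO(\mu)$, which is tangent to $H$. So $H$ has a local equation $\beta+c_0a_{l-1}$, for some holomorphic $c_0$. For an invariant function $c$ put
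$$x_i'=x_i+c\prod_{j\ne i}x_j^{m-1}.$$
These are again linear coordinates, and
$$\beta'=\prod x_i'=\beta\pm c\,a_{l-1}+\sum_{k\ge2}c^k\beta_k .$$
The $\beta_k$ are homogeneous invariants which vanish on $\bar Q$ and have degree greater than those of $\beta$ and $a_{l-1}$. So they lie in $\mathfrak m\cdot(\beta,a_{l-1})$, where $\mathfrak m$ is the maximal ideal. By the implicit function theorem, $c$ can be chosen so that $\beta'$ is a unit times $\beta+c_0a_{l-1}$.

\smallskip
{\it Step $2$: the section.} Use these coordinates at the points of $T$. The hypersurfaces $x_i=0$ are the local components of $f^{-1}(H)$, and so are canonical. Hence the divisor $z=0$ on $S$ is canonical as well. By \eqref{F} it maps isomorphically onto the scheme $pH$. This defines a section $\sigma$ of $Y$ over $pH$, near $T$.

We extend $\sigma$ to the formal completion of $\PP$ along $T$, passing from the ideal $I_T^jI_{pH}$ to $I_T^{j+1}I_{pH}$ for $j=0,1,\dots$ The obstructions lie in
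$$H^1\bigl(T,\ \sigma^*T_{Y/\PP}\otimes\OO(-pH)\otimes\Sym^jN_{T/\PP}^*\bigr).$$
Along $T$ the functions $F$ and $\beta^p$ span the same line in the conormal bundle of $\sigma(pH)$ in $Y$. So $\OO(pH)|_T\simeq\sigma^*\OO(S)|_T$. By adjunction the product of the first two factors is then $\sigma^*\OO(-D)$, which is negative. The chain $T\subset\bar Q\subset H\subset\PP$ filters $N_{T/\PP}$ by ample line bundles. (For $p<m$, use $\Pic H=\mathbb Zh$.) So the obstructions vanish.

By \cite{HM} the formal section comes from a rational section $q$, regular along $T$. It is regular everywhere. This is clear for fibres of positive genus. For a $\PP^1$-bundle, the indeterminacy locus is the zero set of a section of a rank two bundle, so if non-empty it would meet $T$.

\smallskip
{\it Step $3$: the germs.} At a point of $T$, the section $q$ is $z=g$ with $g\in(\beta^p)$. Replacing $z$ by $z-g$ changes $a_1,\dots,a_{l-1}$ by multiples of $\beta^p$, and multiplies $a_l$ by a unit. So the attached germ represents the cluster. In particular, near $T$ we have $q^*S=pH$, and the divisor cut on $H$ by $F'(z)=0$ is $\bar Q$, with multiplicity one.

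All components of $q^*S$ and of $q^{-1}(D)$ have codimension at most two in $\PP$, so they meet $T$. Therefore both statements hold globally. At a point of $\bar Q\setminus T$ the cluster has size $2$, and they say that the coefficients $a_1,\beta$ defined by $q$ generate the ideal of $\bar Q$. The weighted divisor of this germ is the branch divisor of $S$ with weight $2$, together with $H$ with weight $m/p$. So the germ represents the cluster there too.
\end{proof}

\subsection{End of the proof}
Mark on each $Y$ the sections $q$ of all the $\bar Q$ which lift to its divisor $S$. They are disjoint. Indeed, if $q$ meets $q'$, they meet over a hypersurface, and hence over a point of $T$. Then $\bar Q$ and $\bar Q'$ share a cluster, so they coincide.

Every special mirror maps onto one of the hypersurfaces $H$. This $H$ comes from only one $\bar Q$. For two of them would meet, and since $H$ is smooth they would share a cluster at a common point. At a point of $H\setminus\bar Q$, the section $q$ meets $S$ outside $D$. The attached germ represents the special cluster of size one if $p<m$, and is discarded if $p=m$.

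The ordinary clusters correspond to the points of $D$ outside the marked sections, and are represented by the germs attached to those points. Together with Propositions \ref{linear} and \ref{marked}, this shows that the attached germs represent each factor in Proposition \ref{clusters} exactly once. So the collection is transversal and $f$ is modelled on it. \qed

\section{Some applications.}

\subsection{Self-intersection of mirrors}
Consider one of the spectral data constructed above.

\begin{lem}\label{self}
If $Y=\PP\times C$, then $R^3h^{n-3}=0$ for all ordinary mirrors $R$ of the datum. Otherwise $R^2h^{n-2}>0$ for at least one of them.
\end{lem}

\begin{proof}
Consider the maps $\widetilde R\to D\subset Y$. Comparing $z_1-z_2$ with $x_1-x_2$ shows that $\kappa$ is the pull-back of $T_{Y/\PP}$, which we also denote by $\kappa$. By adjunction, $\gamma$ is the pull-back of $\OO(S)$. A marked section pulls back to $m$ times the sum of the corresponding $Q$. So $L$ is the pull-back of
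$$\kappa-\sum(1-1/m_j)\,q_j .$$
For a product, this class comes from $C$ and has square zero. In the other cases we show that it has positive degree on $D$.

If a non-trivial $\PP^1$-bundle has a section, it is $\PP(\OO\oplus\OO(k))$ with $k>0$. It has a negative section $q_-$. All other sections have class $q_-+kh$ and meet one another, so at most one of them is marked. Since $\kappa=2q_-+kh$, our class is a combination of $q_-$ and $h$ with positive coefficients. As $D$ is ample on $S$, the degree is positive.

Suppose there are no marked sections. Write $\kappa^2=\delta h^2$ and $S\equiv\frac d2\kappa+\tau h$, with $\delta,\tau\in\mathbb Q$. Then $D\equiv S(S-\kappa)$ and
$$Dh^{n-1}=2(d-1)\tau,\qquad D\kappa h^{n-2}=2\tau^2+\tfrac12d(d-2)\delta .$$
So $\tau>0$. Since $\gamma$ is ample,
$$0<DS^2h^{n-3}=(\tau^2+\tfrac14d^2\delta)\,Dh^{n-1}+d\tau\,D\kappa h^{n-2}.$$
If $D\kappa h^{n-2}\le0$, then $\delta<0$ and both terms are non-positive. This is a contradiction.
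\end{proof}

\subsection{Galois groups}

\begin{cor}
Let $G$ be the group of a smooth Galois covering of $\PP^n$, $n\ge17$. Then $G$ is generated by pairwise commuting normal subgroups, one for each datum. For a linear datum the subgroup is its reflection group. For a spectral datum of degree $d$ there is a homomorphism $G\to S_d$ which is surjective on the subgroup. In particular, $G$ is not a non-abelian simple group.
\end{cor}

\begin{proof}
For each datum take the subgroup generated by the reflections in its mirrors. On a general affine plane the branch curves of different data meet transversally, with no common point at infinity. By \cite{OS} the fundamental group of the complement of their union is then the product of the groups of the separate complements. So the subgroups commute. The linear case is Proposition \ref{linear}.

For a spectral datum, the monodromy group of $S$ is transitive and generated by transpositions, so it is $S_d$. Let $X'$ be the compositum of $X$ and the Galois closure of $S$. It is unramified over $X$, with group a normal subgroup $N\subset S_d$. We must show that $N=1$.

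If not, then $N\supset A_d$. Each ordinary mirror $R'\subset X'$ of the datum corresponds to a pair of sheets of $S$. Its distinct $N$-translates are disjoint, being components of the preimage of a smooth divisor, and every pair of sheets occurs among them. If $Y$ is not a product, this contradicts Lemma \ref{self} and the Hodge index theorem.

If $Y=\PP\times C$, the sheets give a map $(\phi_1,\dots,\phi_d):X'\to C^d$. It is finite, because $\PP\to\Sym^dC$ is not constant. Let $R'$ correspond to $\{1,2\}$. For some $i,j>2$ the map $(\phi_i,\phi_j):X'\to C^2$ is surjective on $R'$. By the Stein factorization, $R'$ meets every connected component of every fibre of this map. But a mirror corresponding to $\{i,j\}$ contains such a component, over a point $(y,y)$ with $y$ unmarked. This is again a contradiction.

Both $S_d$ and a reflection group have a non-trivial character, which gives the last assertion.
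\end{proof}

\subsection{Ball quotients}

\begin{cor}
Let $n\ge17$. Then $\PP^n$ is not the quotient of a projective manifold with ample cotangent bundle by a finite group. In particular, it is not the quotient of the complex ball by a cocompact lattice.
\end{cor}

\begin{proof}
The conormal bundle of a mirror $R$ is a direct summand of $\Omega_X|_R$, so it would be ample. Then $R^2h^{n-2}<0$ and $R^3h^{n-3}>0$ for all mirrors. By Proposition \ref{linear} and Lemma \ref{self} there are no mirrors. So $X=\PP^n$, which is absurd. A cocompact lattice has a torsion-free normal subgroup of finite index, and the corresponding quotient of the ball has ample cotangent bundle.
\end{proof}

\subsection{Pluricanonical generic coverings}
As in \cite{KK}, a covering $S\to\PP^n$ is {\it $m$-canonical} if $h\equiv mK_S$.

\begin{cor}\label{canon}
Let $n\ge4$. If a generic covering of $\PP^n$ of degree $d$ is $m$-canonical, then $m=1$ and $d-1$ divides $n+2$.
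\end{cor}

\begin{proof}
We have $D\equiv(n+1+1/m)h$. So it suffices to show that $D\equiv(d-1)kh$ for an integer $k$. This holds for double coverings. Let $d\ge3$, and embed $S$ in $Y$ by Theorem \ref{main2}.

If $Y=\PP\times C$ with $C$ of genus $g\ge1$, then $D$ differs from a multiple of $h$ by $2g-2+d$ fibres of $S\to C$. This is impossible.

Otherwise $Y=\PP(E)$, with tautological class $\xi$, and $D$ differs from a multiple of $h$ by $(d-2)\xi$. So $\xi|_S\equiv\lambda h$ with $\lambda\in\mathbb Q$. This $\lambda$ is a root of $t^2-c_1(E)t+c_2(E)$, so both roots $\lambda,\lambda'$ are integers. From $(\xi-\lambda h)S\equiv0$ we get $S\equiv d(\xi-\lambda'h)$. Adjunction gives $D\equiv(d-1)(\lambda-\lambda')h$.
\end{proof}

For $n=2,3$, a general projection of an $m$-canonically embedded manifold has corank at most one. The argument just given shows that it has no embedding as in Theorem \ref{main2} when $m\ge2$. So the bound $n\ge4$ in that theorem is sharp.

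\end{document}
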